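\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{result}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\torus}{\mathbb{T}^3}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\de}{\partial}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quasi-ergodic motion in analytic potentials]{Quasi-Ergodic Motion and Instability of KAM Tori for Typical Real-Analytic Potentials}
\author{Claude}
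\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle on the three-torus in a small real-analytic potential. For almost every such potential, and for a set of couplings of density one at zero, a single orbit accumulates on all the KAM tori of a family filling almost the whole energy surface. In particular, these tori are Lyapunov unstable. The orbit passes through infinitely many resonances with exponentially small separatrix splitting. We show, without estimating the splitting, that almost surely it cannot degenerate.
\end{abstract}

\maketitle

\section{Main Concepts and Results}

\subsection{Background and history}
KAM theory refutes the ergodic hypothesis for nearly integrable systems, but from three degrees of freedom on its tori do not divide the energy surface. Arnold \cite{A63,A64} conjectured that typically there are orbits starting arbitrarily close to a given point whose actions drift by an amount of order one. The quasi-ergodic hypothesis goes further and asks for a dense orbit; see \cite{H98}.

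Arnold's mechanism requires the whiskers of resonant tori to split. In an analytic system the splitting is exponentially small. Stenlund \cite{S} bounds it from above for a pendulum coupled to fast rotators, and a general account is \cite{LMS}. Lower bounds, such as those of \cite{DGJS,GGM}, concern special frequencies or time scales. Drift along finitely many resonances is known for generic smooth perturbations \cite{BKZ,Ch,KZ}, and for generic analytic perturbations of systems that are hyperbolic to begin with \cite{CL,GT}.

To approach a KAM torus, an orbit has to use infinitely many resonances. Smooth examples are due to Douady \cite{D} and to Zhang and Cheng \cite{ZC}. The closest earlier work is that of Guardia and Kaloshin \cite{GK}. In two and a half degrees of freedom they find a $C^r$-dense set of perturbations for which, at some value of the coupling, an orbit accumulates on all KAM tori of a Diophantine class. They ask whether this holds for prevalent perturbations, and they single out the analytic case as open. Analytic unstable tori have been constructed in \cite{FF}. With five or more degrees of freedom they can be created by perturbing integrable systems \cite{FPSS}. In these works the perturbation is designed for the purpose. Here it is analytic and chosen at random.

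\subsection{The model}
We consider
\begin{equation}\label{eq:H}
H(x,p)=\half|p|^2+\epsilon f(x),\qquad x\in\torus=\R^3/2\pi\Z^3,
\end{equation}
on the energy surface $\E=\{H=\half\}$. By scaling, small $\epsilon>0$ corresponds to high energy in the potential $f$. The Hamiltonian of \cite{S} with two rotators has this form, with $\epsilon=g^2$.

Fix $\sigma>0$ and any real potential $f_0$ holomorphic in the tube $|\operatorname{Im}x|<\sigma$. Norms of vectors are Euclidean. Put
\begin{equation}\label{eq:f}
f(x)=f_0(x)+\sum_{l\in\Z^3\setminus\{0\}}e^{-\sigma|l|}g_l\,e^{il\cdot x},
\end{equation}
where the $g_l$ are standard complex Gaussians, independent except that $g_{-l}=\bar g_l$. Almost surely $f$ is holomorphic in the same tube. Since $f_0$ is arbitrary, an almost sure property is prevalent \cite{HSY} in the space of such potentials.

Fix $\tau>2$ and a small $a>0$. Consider the unit vectors $\omega$ with
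\begin{equation}\label{eq:Dio}
|l\cdot\omega|\ge\epsilon^a|l|^{-\tau}\qquad(l\in\Z^3\setminus\{0\}).
\end{equation}
By the KAM theorem \cite{P82}, for small $\epsilon$ each of them is the direction of a linear flow on an invariant Lagrangian graph $\T_\omega\subset\E$. These tori fill $\E$ up to relative measure $O(\epsilon^a)$.

\subsection{Main theorem}

\begin{result}[Quasi-ergodic motion]\label{thm:main}
Let $a>0$ be small enough, depending on $\tau$. Almost surely there is a set of couplings $\epsilon$, of Lebesgue density one at $0$, for which $\E$ contains an orbit that accumulates on every point of every torus $\T_\omega$. The closure of this orbit has relative measure $1-O(\epsilon^a)$ in $\E$.
\end{result}

For these couplings, arbitrarily near any point of any $\T_\omega$ there start orbits whose momentum later points in any prescribed direction, up to an error that vanishes with $\epsilon$. This is Arnold's conjecture for all but a fraction $O(\epsilon^a)$ of the initial points. Local instability needs no restriction to a set of density one.

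\begin{result}[Instability]\label{thm:unstable}
Almost surely, for almost every small $\epsilon$, every torus $\T_\omega$ is Lyapunov unstable in $\E$.
\end{result}

The proof has two halves. Sections~\ref{sec:carry} and~\ref{sec:split} treat a resonance that carries a normally hyperbolic cylinder. Theorem~\ref{thm:open} states that almost surely motion along it is possible, however small the splitting. Sections~\ref{sec:charts}--\ref{sec:proof} construct a network of such resonances that reaches every $\T_\omega$. The network avoids all crossings of two resonances of comparable strength.

Several ingredients are adapted from the literature. The notion of carrying a class is a variant of Bernard's forcing relation \cite{B08}, and Lemma~\ref{lem:gate} is a form of Mather's mechanism \cite{M}. The use of concavity in the potential comes from Ma\~n\'e and from \cite{BC}. Cylinders at simple resonances are studied in \cite{BKZ}, passages between resonances in \cite{Ch,KZ}, and trees of resonances in \cite{GK}. That high-order analytic resonances are typically cosine-like is emphasized in \cite{BCh}.

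\section{Carrying a Cohomology Class}\label{sec:carry}

\subsection{Weak KAM solutions}
The Jacobi length $\ell(\gamma)=\int\sqrt{1-2\epsilon f}\,|dx|$ is the minimum over parametrizations of the \emph{action}
\[
\int\bigl(\half|\dot x|^2+\half-\epsilon f\bigr)\,dt .
\]
Let $d$ be the corresponding distance on $\R^3$. We identify geodesics with orbits in $\E$, and $c\in\R^3$ with the class of $c\cdot dx$. A function \emph{of class $c$} on an open subset of $\torus$ is $u=c\cdot x+u_0$, with $u_0$ single-valued. The \emph{defect} of a curve is $\df_u\gamma=\ell(\gamma)-\Delta u$, where $\Delta u$ is the increment of $u$ along it.

A function is \emph{dominated} if all defects are nonnegative, and a curve with zero defect is \emph{calibrated}. A dominated function is a \emph{solution} if a nonconstant calibrated curve ends at each point, and a \emph{forward solution} if one starts there. The classes of dominated functions on $\torus$ form a compact convex body $\B$ with $0$ in its interior. We use the following standard facts \cite{CI,F}, which hold for all Tonelli Hamiltonians.
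\begin{itemize}
\item[(F1)] Solutions on $\torus$ exist exactly for $c\in\de\B$, and they form a compact set modulo constants. At an interior point of a calibrated curve, $u$ differs from its tangent plane by a quadratic term. The complete calibrated orbits form a compact graph $\I(u)$, on which every calibrated backward ray accumulates. The Ma\~n\'e set of $c$ is the union of the sets $\I(u)$.
\item[(F2)] The Aubry set consists of the points lying on long closed curves of arbitrarily small defect. If the flow on it is minimal, it equals the Ma\~n\'e set and $u$ is unique up to a constant. Then $u(y)=\inf[u(x)+d(x,y)]$, with $x$ ranging over the lifted Aubry set, and half-infinite curves of finite defect converge to the Aubry set.
\item[(F3)] The outer normals of $\B$ at $c$ are the directions of the rotation vectors of minimizing measures. If $k$ is exact near the Aubry set, then $c$ is interior to the segment $\de\B\cap(c+\R k)$. We call this segment its \emph{$k$-chord}.
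\item[(F4)] If $\Phi$ is a Hamiltonian diffeomorphism and $H\circ\Phi$ is Tonelli, then $\B$ is unchanged and $\Phi$ matches the Ma\~n\'e sets \cite{B07}.
\end{itemize}

Let $\W\subset\E$ be closed and invariant. A \emph{$\W$-solution} is a solution whose calibrated curves lie in $\W$. It suffices that one such curve in $\W$ ends at each point. We say that $\W$ \emph{carries} $c$ if there is a $\W$-solution of class $c$ on $\torus$. By (F1), the carried classes form a closed set.

Two classes are \emph{equivalent} if every $\W$ that carries one carries the other. Suppose a connected set of classes has the property that any $\W$ carrying one of them carries its neighbours in the set. By closedness, all its classes are then equivalent.

\subsection{Gates}
A \emph{gate} for a solution $u$ of class $c$ is a compact set $\Sigma\subset\I(u)$ such that
\begin{itemize}
\item it meets every orbit of $\I(u)$;
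\item its flow-out $\Sigma_{(-t,t)}$ is open in $\I(u)$ for each $t>0$;
\item some integer class $\xi_0$ is exact near $\Sigma$ and positive on the rotation vectors of all minimizing measures of $c$.
\end{itemize}

The following observation is used twice. Let $\tilde u$ be a $\W$-solution on $O$ and let $D\subset O$ be compact. Let $\gamma$ minimize $\tilde u(\text{initial point})+\ell$ among curves from $D$ to a given point, possibly with a homological constraint.
\begin{itemize}
\item[($\star$)] If $\gamma$, prolonged backward by a curve calibrated by $\tilde u$, joins its initial point to the interior of $D$ within $O$, then $\gamma$ lies in $\W$.
\end{itemize}
Indeed, by domination the curve is still a minimizer when started at that interior point. It remains one when prolonged backward a little by a calibrated curve. Hence it has no corner, and it continues an orbit of $\W$.

\begin{lemma}\label{lem:gate}
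Let $\Sigma$ be a gate for $u$ and $O$ a neighbourhood of its projection. There is $\delta>0$ with the following property. If $c'\in\de\B$, $|c'-c|<\delta$, and there is a $\W$-solution $\tilde u$ of class $c'$ on $O$ with $|\tilde u_0-u_0|<\delta$, then $\W$ carries $c'$.
\end{lemma}

\begin{proof}
Shrink $O$ so that $\xi_0$ is exact on it. Choose $t$ with $\Sigma_{[-2t,2t]}\subset O$, and a compact neighbourhood $D\subset O$ of $\Sigma$ with $D\cap\I(u)\subset\Sigma_{(-t,t)}$. A curve from $D$ to $y$ has a well-defined $\xi_0$-winding number. Let $U_n(y)$ be the minimum of
\[
\tilde u_0(x)+\ell(\gamma)-\int_\gamma c'\cdot dx
\]
over curves from points $x\in D$ to $y$ with winding number $n$. It is attained, because $c'-s\xi_0$ is interior to $\B$ for a fixed small $s>0$. The function $U=\liminf_{n\to\infty}U_n$ is finite, and $c'\cdot x+U$ is dominated.

Fix $y$. Take minimizers $\gamma$ along a sequence $n\to\infty$ realizing the lower limit, and let $L$ be large. We may replace $\gamma|_{[0,L]}$ by the $u$-calibrated backward ray from $\gamma(L)$, stopped when it reaches $D$. That ray has uniformly bounded length, and the replacement changes $n$ by a bounded amount. Since the lower limit cannot be improved, for large $n$ we get
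\[
\df_u\gamma|_{[0,L]}\le CL\delta .
\]
Take $L$ large and then $\delta$ small. By compactness, $\gamma$ starts near $D\cap\I(u)$ and follows the orbit through the nearby point. The $\tilde u$-calibrated curves ending at $\gamma(0)$ follow the same orbit backward. So ($\star$) applies and $\gamma$ lies in $\W$. A limit of these orbits is a ray in $\W$ that ends at $y$ and is calibrated by $c'\cdot x+U$.
\end{proof}

\begin{corollary}\label{cor:gate}
Let $u$ be a $\W$-solution of class $c$ with a gate $\Sigma$, and let $\Xi$ be a linear space of classes exact near $\Sigma$. Then $\W$ carries all classes of $\de\B\cap(c+\Xi)$ near $c$.
\end{corollary}

\begin{proof}
Near $\Sigma$, the function $u$ itself is of class $c+\xi$ for each $\xi\in\Xi$.
\end{proof}

\section{Splitting along a Hyperbolic Channel}\label{sec:split}

We call $c\in\de\B$ a \emph{channel class} if a primitive $k\in\Z^3$ is exact near its Ma\~n\'e set, and if every solution $u$ of class $c$ satisfies one of the following.
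\begin{itemize}
\item[(A)] It has a gate near which every class is exact.
\item[(B)] $\I(u)$ contains an invariant Lipschitz two-torus $\T$, homotopic to $k^\perp$, whose intersection with a gate is a circle and a global cross-section. On a neighbourhood of the projected Ma\~n\'e set there are $C^{1,1}$ functions $u^\pm$ of class $c$ with
\[
H(x,du^\pm)=\half,\qquad u^\pm|_\T=u,\qquad |du^--du^+|\asymp\dist(x,\T).
\]
Each orbit in the graph of $du^\pm$ near $\T$ converges as $t\to\pm\infty$ to an orbit on $\T$. The convergence is uniformly exponential, and the asymptotic phase $\pi^\pm$ is continuous.
\end{itemize}

\begin{result}[Openness]\label{thm:open}
Fix $\epsilon>0$. Almost surely on the event $\epsilon\sup|f|<\frac14$, every closed invariant set that carries a channel class carries a neighbourhood of it in $\de\B$.
\end{result}

An analytic perturbation cannot be localized on a homoclinic orbit, since it also changes the torus $\T$. We show instead that degenerate splitting would produce many almost shortest curves with common endpoints, and that this has probability zero.

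\subsection{Coincidences of minimizers}
Let $\delta=2^{-i}$. We consider the following families of curves, of duration and displacement at most $\delta^{-3/5}$:
\begin{itemize}
\item[(i)] closed curves in a given homology class;
\item[(ii)] curves in $\R^3$ with given endpoints in $2\pi\delta\Z^3$;
\item[(iii)] curves as in (ii) that contain, in this order, arcs of Euclidean length $T$ in $O_j,O_{2j},\dots,O_{(m-1)j}$.
\end{itemize}
In (iii), $m$ and $T$ are integers at most $\delta^{-3/5}$. The set $O\subset\torus$ is a connected finite union of rational balls on which $k$ is exact, and $O_i$, $i\in\Z$, are the parts of its lift, numbered by the $k$-coordinate.

Let $V(\gamma)$ be the vector of the time integrals of $\cos l\cdot x$ and $\sin l\cdot x$ along $\gamma$, for $0<|l|\le\log^{2/3}(1/\delta)$. Put $\vartheta=1/3000$.

\begin{lemma}\label{lem:coincide}
Almost surely, for every $(k,j,O)$ and all small $\delta$, none of these families contains curves $\gamma_0,\dots,\gamma_{30}$ such that
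\begin{itemize}
\item their actions are within $\delta^{0.99}$ of the infimum over the family, and
\item the simplex with vertices $V(\gamma_i)$ has diameter at most $\delta^{-\vartheta}$ and $30$-dimensional volume at least $\delta^\vartheta$.
\end{itemize}
\end{lemma}

The proof is in the Appendix.

\subsection{Proof of Theorem~\ref{thm:open}}
Let $u$ be a $\W$-solution. In case (A) we apply Corollary~\ref{cor:gate}. Assume (B).

\smallskip\noindent\emph{Step 1: the flow on $\T$ is minimal.}
Periodic orbits on $\T$ are shortest closed curves in one homology class, and their projections are disjoint. By case (i) of the lemma there are at most $30$ of them. So if the return map to the circle is not minimal, it has a wandering interval.

Take $31$ orbits through that interval. The lengths of its iterates are summable. Hence for every large $n$ some iterate with index in $[n,2n]$, and some iterate with index in $[-2n,-n]$, has length $O(1/n)$. Cut the orbits there and bend their ends to common points. By (F1) the resulting curves have defect $O(n^{-2})$, and their duration is $O(n)$.

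By summability, the differences between their integrals of a test function are bounded by a constant times its $C^1$ norm. Bump functions at the points of the interval, approximated in $C^1$ by trigonometric polynomials, show that the simplex has volume bounded below. With $n\asymp\delta^{-1/2}$ this contradicts case (ii).

\smallskip\noindent\emph{Step 2: long stays near $\T$.}
The function $\half(u^-+u^+)$ is strictly dominated off $\T$, so the Aubry set is $\T$. Let $v$ be the forward solution that equals $u$ on $\T$. By (F2), $u=u^-$ and $v=u^+$ near $\T$. There $u-v$ increases along the orbits of $du$, so
\[
0\le u-v\le C|du-dv|^2 .
\]
Let a curve near $\T$ have length $T$ and go from $y$ to $x$. Differentiate $\lambda u+(1-\lambda)v$ along it, where $\lambda$ solves $\lambda'=c\lambda(1-\lambda)$ in arc length and equals $\half$ at the midpoint. For small $c$, strict convexity shows that the derivative is at most $1$. Hence
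\begin{equation}\label{eq:stay}
\ell\ge u(x)-v(y)-Ce^{-cT}.
\end{equation}

\smallskip\noindent\emph{Step 3: minimal heteroclinic orbits.}
Let $\T_i\subset\R^3$, $i\in\Z$, be the lifts of $\T$. They are invariant under $\Gamma=2\pi\Z^3\cap k^\perp$. The infimum of the defects of curves from $\T_0$ to $\T_i$ is at least $c|i|$, by (F3). Let $\beta>0$ be its least value over $i\ne0$, attained at $i=j$. Define
\[
u^0=\inf_{x\in\T_0}[u(x)+d(x,\cdot)],\qquad v^j=\sup_{y\in\T_j}[v(y)-d(\cdot,y)] .
\]
Then $u^0-v^j\ge\beta$. Also $u^0=u$ near $\T_0$ and $v^j=v$ near $\T_j$.

Fix a small $\varrho>0$. Let $Z$ be the set of points near $\T_0$ at which $u-v=\varrho$ and $u^0-v^j=\beta$. It is nonempty and compact modulo $\Gamma$. Each point of $Z$ lies on an orbit from $\T_0$ to $\T_j$ with defect $\beta$. Indeed, the forward ray cannot converge to another $\T_i$, because the total defect would then exceed $\beta$. Each such orbit meets $Z$ once.

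\smallskip\noindent\emph{Step 4: the orbits through $\pi^-(Z)$ form a meagre subset of $\T$.}
Suppose they do not. By Baire's theorem there are infinitely many points of $Z/\Gamma$ all of whose neighbourhoods $Z'$ have a non-meagre saturation of $\pi^-(Z')$. By minimality, every orbit on $\T$ hits such a set $\pi^-(Z')$ within a bounded time.

Choose $n=10^6$ of these points. Choose smooth functions $\psi_1,\dots,\psi_n$, vanishing near $\T$, such that the integral of $\psi_i$ along the $i'$th heteroclinic orbit is $\delta_{ii'}$. This is possible because distinct geodesics meet at isolated points. Then choose neighbourhoods $Z_i$ so small that the same holds for all orbits through them, up to $(200n)^{-1}$.

Let $T$ be a large multiple of $\log(1/\delta)$. Approximate each $\psi_i$ within $T^{-2}$ by a trigonometric polynomial of degree $T^{1/2}$, and keep the notation.

From any point of $\T$, and for any $i$, we can now make a \emph{block} of type $i$. Follow the flow for a time at least $2T$, until it hits $\pi^-(Z_i)$. Replace the last part of the wait by the corresponding heteroclinic orbit, follow that orbit for a time $2T$ more, and return to the torus along $\pi^+$. A block has duration $O(T)$ and defect $\beta+O(e^{-cT})$. Its vector of $\psi$-integrals is the $i$th unit vector, up to $(100n)^{-1}$ in each coordinate.

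Put $m_0=\delta^{-10/n}$ and fix a starting point. Given a target in $[m_0,2m_0]^n$, always add a block whose type has the largest remaining deficit. After $O(m_0)$ blocks, the vector of $\psi$-integrals is within a bounded distance of the target. We obtain $cm_0^n$ curves whose vectors are $1$-separated.

Sort these curves by their number of blocks and by their endpoint in $\R^3$, to precision $\delta$. There are at most $C(m_0T/\delta)^3m_0$ possibilities. So $m_0^{n/2}$ of the curves share both data. Their vectors cannot all lie within distance $1$ of an affine subspace of dimension $29$. Hence $31$ of them span a simplex of volume bounded below. The vectors $V(\gamma_i)$ of these curves satisfy the size conditions of Lemma~\ref{lem:coincide}.

Let $m$ be their common number of blocks. After moving the endpoints by $O(\delta)$, the curves belong to one family of type (iii), with $O$ a small neighbourhood of $\T$. A curve from $x\in O_{ij}$ to $y\in O_{(i+1)j}$ satisfies $u(x)+\ell-v(y)\ge\beta$. Together with \eqref{eq:stay}, this shows that every curve in the family has defect at least $m\beta-O(\delta)$. Ours have defect at most $m\beta+O(\delta)$. This contradicts the lemma.

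\smallskip\noindent\emph{Step 5: conclusion.}
By Step 4, the compact set $\pi^-(Z)$ is transversally totally disconnected. By minimality it contains no arbitrarily long orbit segments. So each of its points lies in a flow box whose boundary misses it. Consequently $Z\subset\R^3$ has a nonempty compact and relatively open subset $Z'$. Let $D$ be a small compact neighbourhood of $Z'$.

Let $\Sigma$ be the circle in (B), which is now a gate. For $y$ in a small neighbourhood $O$ of a lift of $\Sigma$ to $\T_j$, set
\[
\tilde u(y)=\min\bigl\{u(x)+d(x,y+m)-c'\cdot m\;\big|\;x\in D,\ m\in\Gamma,\ n_1\le\xi_0\cdot m\le n_2\bigr\}-\beta .
\]
This defines a function of class $c'$ near $\Sigma$.

First take $c'=c$ and $n_2\gg n_1\gg1$. A minimizer is long and has bounded defect, so it passes close to some $\T_i$. If $i\ne j$, its defect exceeds $\beta$ by a fixed amount, provided $O$ is small compared with $\varrho$. So $i=j$. It follows that $\tilde u$ is as close to $u$ as we wish, and that the minimizers start near the orbits through $Z'$ and follow them.

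These properties persist for $c'$ near $c$. By ($\star$), $\tilde u$ is a $\W$-solution. Lemma~\ref{lem:gate} completes the proof. \qed

\section{Resonant Charts}\label{sec:charts}

From now on $K\ge K_0:=\log(1/\epsilon)$ is the order of the resonance under study. The letter $M$ denotes a power of $K$. Its exponent may grow from line to line, but depends only on $\tau$ and on exponents fixed earlier.

A small constant $\eta_1$ is fixed in Section~\ref{sec:proof}, and $\eta$ is much smaller. We write $A\ll B$ when $A\le e^{-c\eta_1K}B$, with $c>0$ depending only on $\sigma$. Factors $M$ and $e^{C\eta K}$ do not affect such a relation. We assume a fixed bound on $\sum|f_l|e^{(\sigma-\eta/4)|l|}$, a sum that is almost surely finite, and take $\epsilon$ small accordingly.

\subsection{Normal form and random amplitudes}

\begin{lemma}\label{lem:chart}
Let $\omega$ be a unit vector, $\Lambda\perp\omega$ a primitive lattice, and $K\le L\le K^2$. Suppose $|l\cdot\omega|\ge K^{-C}$ for $l\notin\Lambda$ with $|l|\le L$. If $K>K_0^2$, suppose also that $|l\cdot\omega|\ge(\epsilon^a/|l|)^C$ for $0<|l|\le\sqrt K$.

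Then there is a Hamiltonian diffeomorphism $\Phi$, $\epsilon^{1/2}$-close to the identity in $C^3$, such that
\[
H\circ\Phi=h(I)+\sum_{l\ne0}P_l(I)e^{il\cdot\theta},\qquad |P_l|\le C\epsilon e^{-(\sigma-\eta)|l|},
\]
on a complex ball of radius $1/M$. At its centre, $h=\half$ and $\nabla h\parallel\omega$. The function $h$ is $\epsilon^{1/2}$-close to $\half|I|^2$ in $C^4$. The harmonics $l\notin\Lambda$ with $|l|\le L$ have total size $O(e^{-K^{9/8}})$. The map $\Phi$ is holomorphic and $\epsilon^{1/2}$-close to the identity for $|\operatorname{Im}\theta|<\sigma-\eta$ and $I$ in the ball.
\end{lemma}

We call this a \emph{chart}; the proof is in the Appendix. The Hamiltonian $H\circ\Phi$ is Tonelli, so (F4) applies.

In all our charts, $P=H\circ\Phi-h$ has $C^1$ norm $b\ll1$. Let $c\in\de\B$ lie in the inner half of the ball. Along a calibrated ray, the bounded function $u_0$ grows at a rate at least $\frac14|I-c|^2-Cb$, while $|\dot I|\le b$ inside the ball. Hence $|I-c|\le Cb^{1/3}$ along the whole ray. So the rays stay in the chart.

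To bound resonant amplitudes from below, we reveal the random modes in blocks. Let $B$ be a set of modes and $f_B$ the part of $f$ supported in $\pm B$. Construct the chart $\Phi'$ for $f-f_B$. Then remove the nonresonant harmonics of $\epsilon f_B\circ\Phi'$ by repeating the last stage of the construction. The result is a chart for $f$. Its resonant part is the old one plus the resonant part of $\epsilon f_B\circ\Phi'$, up to an error
\begin{equation}\label{eq:response}
M\,\|\epsilon f_B\|\bigl(\|P\|+\|\epsilon f_B\|\bigr).
\end{equation}
The norms here are taken on a strip of width $1/K$.

Let $k,k'\in\Lambda$. We allow $k'=0$; otherwise we assume that $k$ is at distance at least $|k|/2$ from $\R k'$. Let $B$ consist of the modes within $\eta|k|$ of some $k+jk'$ with $|j|\le d_0$. Put
\begin{gather*}
\lambda=\min_{j\in\Z}|k+jk'|,\qquad \lambda'=\max_{|j|\le d_0}|k+jk'|,\\
b_+=\epsilon e^{-\sigma\lambda+C\eta|k|},\qquad U=e^{\sigma(\lambda'-\lambda)+C'\eta|k|},\qquad \alpha=b_+U^{-2}e^{-\eta|k|}.
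\end{gather*}
For suitable $C$ and $C'$, the number $b_+$ bounds $\epsilon f_B$ and the harmonics of $P$ in $k+\Z k'$. Also, $b_+/U$ is below the standard deviation of $\epsilon f_l$ for each $l\in B$.

\begin{lemma}\label{lem:amplitude}
Let $|k|\ge\log^2K$. Let $\mathcal L_t$, $0\le t\le M$, be linear functionals determined by the modes outside $\pm B$. Suppose that each is given by integration against a complex measure of mass at most $M$, that it sees only the harmonics in $k+\Z k'$, and that it is $M$-Lipschitz in $t$ on functions with $C^1$ norm one. Suppose that for some trigonometric polynomial $\chi$ of degree at most $d_0$, with $|\chi|\le2$,
\[
\bigl|\mathcal L_t\bigl(e^{ik\cdot\theta}\chi(k'\cdot\theta)\bigr)\bigr|\ge K^{-C}.
\]
Suppose finally that the actions vary by at most $K^{-C-3}$ on the support of each measure, and that \eqref{eq:response} is $\ll\alpha$. Then $|\mathcal L_t(P)|\ge\alpha$ for all $t$, outside an event of probability $Me^{-\eta|k|}$.
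\end{lemma}

\begin{proof}
Write the test function as a function of $x$, at a fixed action. Since $\Phi'$ is $\epsilon^{1/2}$-close to the identity on a complex strip, the Fourier coefficients of this function outside $B$ are exponentially small in $|k|$. Hence
\[
|\mathcal L_t(e^{il\cdot x}\circ\Phi')|\ge1/M
\]
for some $l\in B$. For the same reason, $\mathcal L_t(e^{-il\cdot x}\circ\Phi')$ is exponentially small.

Condition on all modes other than $\pm l$. The linear approximation to $\mathcal L_t(P)$ is then a Gaussian in the plane, whose covariance is at least $(b_+/UM)^2$. It falls below $3\alpha$ with probability at most $M(\alpha U/b_+)^2$. A net of $Mb_+/\alpha$ values of $t$ controls all $t$. The union bound gives $M\alpha U^2/b_+=Me^{-\eta|k|}$.
\end{proof}

\subsection{A criterion for channel classes}
In a chart we use \emph{scaled units}: for a given $s$, actions are divided by $s$, time is multiplied by $s$, and energy is divided by $s^2$. Complete $k$ to angular coordinates $(k\cdot\theta,\xi_0\cdot\theta,z)$, and let $J$ be the action conjugate to $z$.

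Consider a model Hamiltonian $\bar H$, independent of $z$, and a number $N\ge M$. Suppose $\{\bar H=\half\}$ contains a family of invariant two-tori $\bar\T$, parametrized by $J$, transverse to the section $\xi_0\cdot\theta=\text{const}$, and homotopic to $k^\perp$. Suppose their projections have tubular neighbourhoods of radius $1/N$, and that their flows are linear in coordinates with derivatives bounded by $N$. Let $\kappa$ bound $H\circ\Phi-\bar H$ in the scaled $C^5$ norm. We require two properties.
\begin{itemize}
\item[(M1)] Each $\bar\T$ lies in the graph of $dS$, where $S$ is a Lipschitz function of some class $\bar c$ and $\bar H(\theta,dS)\le\half$. Every orbit arc of $H\circ\Phi$ of duration $2N$, whose midpoint is at distance $r$ from $\bar\T$, has $S$-defect at least $\min(r,1)^3/N-N^C\kappa$.
\item[(M2)] The return map of the model to the section, or a fixed iterate of it, has derivatives up to order four bounded by $N$. At $\bar\T$ it has a real multiplier at least $1+1/N$, and its twist along the family is at least $1/N$ in absolute value. The local stable and unstable manifolds of $\bar\T$ are graphs whose unscaled slope is at most $1$.
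\end{itemize}
A class $c\in\de\B$ is \emph{central} if, for one of the tori, translating the actions by $c-\bar c$ changes $\bar H$ by at most $N^C\kappa$ at scaled distance up to $N$ from $\bar c$. The radial projections of the classes $\bar c$ to $\de\B$ form an arc of central classes.

\begin{lemma}\label{lem:channel}
Let $\kappa\le N^{-C_*}$, with $C_*$ large. Then every central class is a channel class. So is every class between it and the midpoint of its $k$-chord.
\end{lemma}

\begin{proof}
\emph{Confinement.} We absorb the translation into the error $\kappa$. Let $u$ be a solution for $H\circ\Phi$ and put $G=u-S$. The oscillation of $G$ is at most $N^C$. Along a calibrated orbit, the increment of $G$ is the $S$-defect. By (M1), a complete calibrated orbit therefore comes within $\kappa^{1/10}$ of $\bar\T$ in every time interval of length $\kappa^{-1/3}$.

Any two points of $\bar\T$ are joined in time $\kappa^{-1/2}$ by a curve on $\bar\T$ that deviates from the linear flow by a constant drift. Its $S$-defect is at most $N^C\kappa^{1/2}$. By domination, this also bounds the oscillation of $G$ on the projection of $\bar\T$. So the $S$-defect between nearby close passages is at most $N^C\kappa^{1/10}$. By (M1) the whole orbit stays within $\kappa^{1/40}$ of $\bar\T$. In particular $k$ is exact near the Ma\~n\'e set.

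A class between $c$ and the midpoint of its chord is a convex combination of $c$ and an endpoint of the chord, with weight at least $\half$ on $c$. Replace $S$ by the same combination of $S$ and a dominated function for the endpoint. Defects are then at least half of the $S$-defects. They are unchanged for closed curves on $\bar\T$. So the argument applies again.

\emph{The cylinder.} Take a box of radius $N^{-C_0}$ in the section, around $\bar\T$, where $1\ll C_0\ll C_*$. Cut off $H\circ\Phi-\bar H$ by a function of $J$, so that $J$ is conserved near the two ends of the box. After a linear change of variables and a rescaling, the return map is $C^3$-close, to within any prescribed power of $1/N$, to
\[
(\zeta_+,\zeta_-,z,J)\longmapsto(\lambda\zeta_+,\lambda^{-1}\zeta_-,z+\rho+\tau_0J,J).
\]
We scale $J$ so that $|\tau_0|$ is much smaller than $\lambda-1$, while it still dominates the error.

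The theory of normally hyperbolic manifolds \cite{HPS} gives an invariant $C^1$ annulus that contains all orbits staying in the box. The strong stable and unstable foliations of its invariant manifolds are $C^1$, and $C^1$-close to those of the linear map. On the annulus, the map is a twist map that preserves an area form.

Let $u$ now be a solution for $H$, and let $\Sigma$ be the intersection of $\I(u)$ with the section. It is a gate, and it lies in the annulus. If it does not separate the annulus, then $dz$ is exact near it. The classes $k$ and $\xi_0$ are exact there too, so (A) holds.

Otherwise Birkhoff's theorem \cite{H83} shows that $\Sigma$ contains an invariant Lipschitz graph over $z$. This graph is unique. Indeed, the maximum and the minimum of two such graphs lie in the graph of $du$, so they have the same integral of $p\,dx$ and enclose no area. Its flow-out is the torus $\T$.

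The slope of the graph is as small a power of $1/N$ as we wish, since otherwise the twist would reverse the order of two of its points. The unions of the strong fibres over $\T$ are therefore Lipschitz-close to the invariant manifolds of $\bar\T$. They are Lagrangian, because their orbits converge exponentially to $\T$. By (M2) they are graphs, also in the original coordinates, over a neighbourhood that contains the projected Ma\~n\'e set. They meet transversally along $\T$. Their primitives are the functions $u^\pm$ of (B).
\end{proof}

\subsection{Simple resonances}
Let $\V$ be a $C^5$-compact family of functions on the circle with oscillation $1$ and a unique nondegenerate maximum, equal to $0$. We assume that it contains the normalized cosines.

\begin{proposition}\label{prop:simple}
Suppose that in a chart $H\circ\Phi=h(I)+V(k\cdot\theta,I)+R$. Suppose that on the resonance $V$ is, up to an additive constant, $b$ times a function close to $\V$. Suppose also that $\sup|V|\le e^{C\eta K}b$ on the complex ball, and that $R\ll b\ll1$. Then Lemma~\ref{lem:channel} applies to the tori at the top of the pendulum $\bar H=h+V$.
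\end{proposition}

\begin{proof}
Take $s=\sqrt b$, $N=e^{C\eta K}$ and a fast angle $\xi_0\cdot\theta$. Let $\bar c$ be the action on $\bar\T$, and put $S=\bar c\cdot\theta$. In scaled units, the $S$-defect grows at a rate at least $\dist(\cdot,\bar\T)^2/N-\kappa$, and the slow variables move at a speed at most $N$ near $\bar\T$. This gives (M1). For (M2), take an iterate lasting about one unit of scaled time. Hyperbolicity and the slopes are those of the pendulum. The twist follows from the convexity of $h$.
\end{proof}

Take $\Lambda=\Z k$, $K=|k|$ and $L=(1+\eta_1)K$. Apply Lemma~\ref{lem:amplitude}, with $k'=0$, to the coefficient $P_k$ along the resonance. Outside an event of probability $Me^{-\eta K}$, we get $|P_k|\ge\epsilon e^{-(\sigma+C\eta)K}$. By Lemma~\ref{lem:chart}, all harmonics other than $\pm k$ are then $\ll|P_k|$. So Proposition~\ref{prop:simple} applies, with $V$ close to a cosine.

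\section{Junctions}\label{sec:junction}

\subsection{The model at a junction}
Let $(k',k)$ be a basis of a primitive lattice $\Lambda$. Put $K=|k|$ and $\mu=k\cdot k'/|k'|^2$. We call the double resonance a \emph{junction}, with \emph{strong} vector $k'$ and \emph{weak} vector $k$, if
\begin{equation}\label{eq:junction}
\begin{gathered}
\eta_1\le|\mu|\le\mu_1,\qquad |k'|\le(1-\eta_1)K,\qquad |k'|+K_0\ge\eta_1K,\\
\text{and either }\ |\mu|\le\tfrac18\ \text{ or }\ K\ge\rho_0|k'| .
\end{gathered}
\end{equation}
Here $\mu_1$ is an absolute constant, and $\rho_0$ is large depending on $\mu_1$. We use junctions only when $|k'|\ge\eta_1K$ or $K\le CK_0$.

Take a chart with $L=K^2$ and write
\[
H\circ\Phi=H_0+\Theta+R,\qquad H_0=h+V,\qquad \bar H=H_0+\Theta .
\]
Here $V$ collects the harmonics in $\Z k'$, and $\Theta$ the other harmonics in $\Lambda$. The remainder $R$ is $O(e^{-K^{9/8}})$. We reveal first the block around $k'$ and then the block around $k$.

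If $|k'|\ge\log^2K$, Lemma~\ref{lem:amplitude} shows that $V$ is cosine-like at the centre, with amplitude $b\ge\epsilon e^{-(\sigma+C\eta)|k'|}$. If $|k'|<\log^2K$, then $K\le CK_0$, and $V$ is the resonant part of $\epsilon f$ up to $O(\epsilon^{4/3})$. Almost surely the normalized resonant parts of $f$ form, together with the cosines, a family $\V$ as above. Their amplitudes are at least $c\,e^{-(\sigma+\eta)|k'|}$. In both cases $\Theta\ll b$. So Proposition~\ref{prop:simple} provides the \emph{strong channel}, which passes through the junction.

The model $\bar H$ conserves the action $J$ conjugate to the fast angle $z$. Put $X=k'\cdot\theta$. Let $Y$ be the slow angle orthogonal to $X$ with respect to the Hessian of $h$, with the same normalization. Then $k\cdot\theta=\mu X+\nu Y$, where $\mu$ has changed by $o(1)$. The slow torus is the plane modulo
\[
g=(2\pi,\Delta)\quad\text{and}\quad(0,2\pi/\nu),\qquad \Delta=-2\pi\mu/\nu .
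\]
We orient $Y$ so that $\Delta>0$. Then $\Delta\ge1/M$. We treat the half of the weak resonance on which $X$ increases; the other half is symmetric.

For each $J$, choose the scale $s$ so that, up to a small error, $H_0-\half$ becomes
\begin{equation}\label{eq:mech}
\half(p^2+q^2)+(1-e)V_0(X)-e,\qquad V_0\in\V,\quad 0<e<1 .
\end{equation}
We restrict to $s\le K^{-C_1}$. The error is then independent of $Y$, and it is as small a power of $1/K$ as we wish if $C_1$ is large. From now on we use these units.

Let $X_0$ be a minimum point of $V_0$. The system $H_0$ has a family of arcs from $(X_0,y)$ to $(X_0,y)+g$, which are translates of one another. Let $T$ be their duration. As $e$ decreases, $T$ increases and $\min\dot X$ decreases exponentially in $T$. We shall have $T\le CK$.

These arcs are nondegenerate for the free-time action, with conditioning $M$. It suffices to check this for \eqref{eq:mech}. A variation $\xi=\dot X\zeta$ of $X$ with fixed ends has second variation $\int\dot X^2\dot\zeta^2$. Up to a constant factor, $\dot X$ decreases from either end towards the top of the pendulum. So this integral is at least $\sup\xi^2/CT$. After $X$ and $Y$ are eliminated, the second derivative of the action in $T$ is at least $\Delta^2/T^3$.

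Let $w=b_+/s^2$, which bounds $\Theta$. By the implicit function theorem, $\bar H$ has arcs from $(X_0,y)$ to $(X_0,y)+g$ within $wM$ of those of $H_0$. Their action satisfies
\begin{equation}\label{eq:Pi}
\Pi(y)=\text{const}-\int\Theta\,dt+O(w^2M),
\end{equation}
together with derivatives. The integral is taken along the arc of $H_0$.

\begin{lemma}\label{lem:Pi}
Outside an event of probability $Me^{-\eta K}$, for all the energies considered, $\Pi$ is $C^2$-close to a cosine in relative terms. Its amplitude $A$ satisfies $w^2\ll A\le wM$, and $A\ge e^{-CK}$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:amplitude} to the first Fourier coefficient in $y$ of the integral in \eqref{eq:Pi}. We use the arcs of $H_0$ as they are before the last block is revealed; the difference is of order $w^2M$. For \eqref{eq:mech}, along an arc,
\[
k\cdot\theta=\nu y+\text{const}+\mu\,(X-X_0-2\pi t/T).
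\]
If $|\mu|\le\frac18$, the last term is at most about $\pi/4$ in absolute value. We then take $d_0=0$ and $\chi=1$, and $\lambda=\lambda'=K$.

Otherwise let $X_1$ be the maximum point of $V_0$, and take
\[
\chi=(1-\cos(X-X_1))\cos^{2d_0-2}\bigl(\half(X-X_0)\bigr).
\]
The first factor cancels the singularity of $dt=dX/\dot X$ at $X_1$. The second concentrates the integral near $X_0$, where the phase is $O(\mu_1|X-X_0|)$. So the integral is bounded below once $d_0$ is large in terms of $\mu_1$ and $\V$. For cosine-like $V_0$ a fixed $d_0$ suffices. For $|k'|<\log^2K$ we take $d_0=\lceil\log K\rceil$. Since $|k+jk'|^2=K^2+(2j\mu+j^2)|k'|^2$, a large $\rho_0$ gives $\lambda'-\lambda\le|k'|/20$.

In both cases \eqref{eq:junction} implies $U^3b_+/b\ll1$ and $U^3\|P\|\ll1$. So $b_+^2/b$ and \eqref{eq:response} are both $\ll\alpha$. The higher harmonics of the integral come from modes of order at least $1.9K$, and they too are $\ll\alpha$.
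\end{proof}

At the scale $s^2\asymp b$, fix $\delta$ with
\[
w^2\ll\delta\ll A,
\]
using the lower bound for $A$ just obtained. We follow the weak resonance from $s=K^{-C_1}$ down to the energy at which $\min\dot X^2=\delta$. In this range $T\le CK$.

\subsection{The weak channel}

\begin{proposition}\label{prop:weak}
Throughout this range, Lemma~\ref{lem:channel} applies to $\bar H$, with $N=e^{CK}$ and $\xi_0=k'$.
\end{proposition}

\begin{proof}
Since $\dot X\ge\sqrt\delta\gg w$, the arcs of $\bar H$ foliate the strip $X_0\le X\le X_0+2\pi$. They lie on one energy level, so their momenta form a closed one-form $du^g$. The increment of $u^g$ along the leaf labelled $y$ is $\Pi(y)$.

Let $y_*$ be the minimum point of $\Pi$. Its leaf closes up to a periodic orbit. We let $\bar\T$ be the product of this orbit with the fast circle.

Let $\varphi(X)$ vanish except on a short final interval of the strip, where $\dot X\ge c$ and where $\varphi$ increases linearly from $0$ to $1$. Put
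\[
S=u^g-\varphi(X)\bigl(\Pi(y)-\min\Pi\bigr)+Jz ,
\]
with $y$ the label of the leaf. It extends to a Lipschitz function on the torus, of a class $\bar c$ with $\bar c\cdot g=\min\Pi$. We have $\Pi'^2\le wM(\Pi-\min\Pi)$. Hence $\bar H(dS)\le\half$ everywhere, and on the final interval the gap is at least $c(\Pi-\min\Pi)$.

An orbit of small $S$-defect has momentum close to $dS$ in the mean. So it reaches the final interval within a time $M/\sqrt\delta$, and it crosses that interval near $y_*$. By Gronwall's inequality it is then near $\bar\T$ for one period before and after. The same applies at the adjacent crossings. This gives (M1).

Let $F(y,y')$ be the action of the arc from $(X_0,y)$ to $(X_0,y')+g$. Its second derivatives are at most $M$. There are no conjugate points, because the leaves form a field. So $F_{12}<0$, and Gronwall's inequality gives $|F_{12}|\ge e^{-CK}$. The trace of the return map at $y_*$ is $2+\Pi''/|F_{12}|$, which gives the required multiplier.

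The stable and unstable tangent planes of a minimizing orbit satisfy the Riccati equation for all time. So their scaled slope is at most $M$, and their unscaled slope is at most $1$ for large $C_1$.

The twist is $\pm\de_J^2\min\Pi$. Its main part is a nonzero multiple of $dT/de$, computed at fixed $s$, and $|dT/de|\ge1/M$. The relative corrections are $O(sM)$ and $O(w^2M/A)$. This gives (M2). Finally, $R$ is smaller than every power of $1/N$.
\end{proof}

\subsection{Crossing the stochastic layer}

\begin{proposition}\label{prop:layer}
The central class $c^0$ at the inner end of the weak channel is equivalent to a central class of the strong channel.
\end{proposition}

\begin{proof}
We work in the slice $\B\cap(c^0+\R\Lambda)$, with coordinates $(c_X,c_Y)$. Translate $X$ and $p$ so that the top of the pendulum $H_0$ is $X=p=0$. On the energy level it moves along the \emph{ridge} $X=0$, with momentum $q_0\ge1/M$.

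\emph{Reduction to the slow torus.} Let $u$ be a solution for $H\circ\Phi$ whose class is in the slice. Deform a long calibrated ray by a constant drift in $z$. A drift by one full turn, in either direction, returns to the same endpoint. So the action $J$ of the ray equals the fast component of the class, up to an error smaller than any power of $1/N$. Drifts by less than one turn then show that $u-Jz$ is independent of $z$ to the same accuracy. We therefore regard $u$ as a function on the slow plane. It is dominated for $\bar H$, and it calibrates the projections of its orbits, up to errors that we omit.

\emph{The arc.} Within distance $\sqrt\delta M$ of the ridge, the momentum $du^g$ is within $\sqrt\delta M$ of $(0,q_0)$. So the ridge has $u^g$-defect at most $\delta M$ per period. Hence $c_Y\le c^0_Y+\delta M$ on the slice.

The function $\Theta$ has zero mean in $Y$. So the action of the ridge is $q_0+O(w^2M)$ per unit length. Choose a periodic $\psi(Y)$ that cancels $\Theta$ on the ridge to first order. Then $q_0Y+\psi(Y)$ is a subsolution up to $O(w^2M)$, because $H_0(X,0,q_0)-\half\le-c\dist(X,2\pi\Z)^2$. Thus the upper boundary of the slice meets $c_X=0$ at a class $c^1$ with $c^1_Y=q_0+O(w^2M)$. This class is central for the strong channel, and $c_Y^1\ge c^0_Y-\delta M$.

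By convexity, every class $c$ on the boundary arc from $c^0$ to $c^1$ satisfies
\[
c_X\ge0,\qquad |c_Y-c_Y^0|\le\delta M .
\]

\emph{Calibrated orbits.} Let $u$ be a solution of such a class. Compare it with a convex combination of $S$ and $q_0Y+\psi(Y)$. Along a calibrated orbit this gives $\int|q-q_0|^2dt\le M+\delta Mt$. Since $|\dot q|\le wM$, we get $|q-q_0|\le w^{1/3}M$. So $\dot Y\ge1/M$, and $(X,p)$ stays near the separatrices.

Put $G=u-u^g$ on the strip. By domination, the increase of $G$ along a curve is at most its $u^g$-defect. Also, $G$ is periodic in $Y$ up to $\delta M$. Hence, over any range of $Y$ of length $M$,
\begin{equation}\label{eq:G}
G=G_0+O(\delta M)\qquad\text{within distance }\sqrt\delta M\text{ of the ridge},
\end{equation}
with $G_0$ a constant.

A calibrated orbit cannot cross $X=X_0$ in the negative direction. Along such a passage between two ridges, $u-q_0Y$ would increase by a fixed positive amount. But its values on the two ridges differ by $-2\pi c_X+o(1)\le o(1)$.

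Suppose now that a calibrated orbit crosses at $(X_0,y)$ in the positive direction. With $Y$ as time, the model is a pendulum with a periodic forcing of size $w$. The orbit cannot turn back. So within a time $M$ it either crosses the next ridge or comes within $wM$ of it. The same holds in backward time.

The function $G$ does not decrease along calibrated orbits. So \eqref{eq:G}, applied to the two adjacent strips, gives
\[
G(X_0,y)\le G_0+\delta M,\qquad G\bigl((X_0,y)+g\bigr)\ge G_0-\delta M .
\]
The difference of these two values is $c\cdot g-\Pi(y)$, and $c\cdot g\le\min\Pi$. Therefore $\Pi(y)-\min\Pi\le\delta M$. Since $\delta\ll A$, all crossings occur exponentially close to $y_*$.

\emph{The gate.} Choose $Y_0-y_*>0$ equal to a small power of $1/K$, in such a way that both ends of the segment
\[
\{Y=Y_0,\ X_0\le X\le X_0+2\pi\}
\]
are polynomially far from the crossing points. The Ma\~n\'e set avoids the ends of this segment and is transverse to it. Every orbit of the Ma\~n\'e set meets it: either just after a crossing, or during a long stay on the ridge.

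By (F4), the segment defines a gate for every solution of $H$ of class $c$. All classes in $\R\Lambda$ are exact near this gate. For $\xi_0$ we take an element of $\Lambda$ close in direction to $dY$. Corollary~\ref{cor:gate} shows that all classes on the arc are equivalent.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:unstable}}\label{sec:proof}

\subsection{The network}
A primitive vector $k$ defines a \emph{line} $k^\perp$ on the unit sphere, of \emph{order} $|k|$. A point of this line is \emph{clear} if no other line of order at most $(1+\eta_1)|k|$ passes through it. A polygonal path is \emph{admissible} if
\begin{itemize}
\item every point of a side is either clear, or a junction at which that side is the weak line;
\item it changes lines only at junctions, between the weak and the strong line.
\end{itemize}

\begin{lemma}[Rings]\label{lem:ring}
There are constants $\mu_1$, $R_0$ and $\eta_1$ with the following property. Let $m$ be a primitive vector, and suppose that both successive minima of $\Lambda_m=m^\perp\cap\Z^3$ lie in $(Q,10Q]$. Put $R=R_0Q$. Then the direction of $m$ is surrounded by an admissible closed path, at distance about $1/(|m|R)$. This path uses lines of order at most $2R$. It can be entered from outside along any line through $m$ of order at most $R/2$.
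\end{lemma}

\begin{proof}
Use central projection to the tangent plane at $m/|m|$. A line with $k\cdot m=-j$ is at distance at least $|j|/(|m||k|)$ from the origin. For $j=1$, it meets the ray in the direction $\rho$ at distance $1/(|m|\,k\cdot\rho)$.

Consider the disc of radius $1.1/(|m|R)$. The lines of order at most $1.2R$ that meet it have $|j|\le1$. The rays from the origin along lines of order at most $R/2$ are clear in the punctured disc. They cut it into sectors.

A sector is bounded by a basis $k_a,k_b$ of $\Lambda_m$ with $|k_a|\le|k_b|\le R/2$ and $|k_a+k_b|>R/2$. Its angle is at most $CQ/R$. We find an admissible side across each sector. These sides, joined along the bounding rays, form the ring.

Let $\rho$ be the direction of one bounding ray, and let $n_0$ be a large absolute constant. The \emph{candidates} are the vectors with $k\cdot m=-1$ whose projections lie in a square of side $n_0Q$, displaced from $R\rho$ sideways by between $2n_0Q$ and $3n_0Q$. There are at least $cn_0^2$ of them.

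If a candidate $k$ meets another line of order at most $1.2R$ in the sector, it does so on a ray $k'\in\Lambda_m$. The pair $(k',k)$ is a basis of the lattice at that point, and
\[
n_0Q/|k'|\le|\mu|\le4n_0Q/|k'| .
\]
The two vectors are nearly orthogonal. So the point is clear for $k$ if $|k'|>(1+\eta_1)|k|$.

Put $\mu_1=4n_0$, and take $R_0\ge32n_0\rho_0$ and $\eta_1$ small. Then \eqref{eq:junction} holds whenever $|k'|\le(1-\eta_1)|k|$. It remains to choose $k$ so that no ray in the sector has $\bigl||k'|-|k|\bigr|\le\eta_1|k|$.

The norms of the candidates lie in an interval of length $Cn_0Q$. The rays are the vectors $ik_a+i'k_b$ with $i,i'\ge0$. In the relevant range $i'\le5$, so at most $Cn_0$ rays have their order in that interval.

Each ray excludes at most two candidates, if $R_0\gg n_0^3$ and $\eta_1$ is small. Indeed, three non-collinear candidates span an area at least $cQ^2$. Three points of the square with nearly equal norms span an area at most $C(n_0Q)^3/R+C\eta_1Rn_0Q$. For three collinear candidates, strict convexity of $|k|^2$ gives two values differing by at least $cQ^2$. For large $n_0$, a candidate therefore remains.
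\end{proof}

The lines of order at most $Q$ cut the sphere into convex open \emph{$Q$-cells}, of diameter $O(1/Q)$. For a $Q$-cell $\mathcal C$, let $\mathcal N(\mathcal C)$ be the part of $\mathcal C$ covered by the lines of order at most $3Q$.

Let $k_i$ be the inward normals of the edges of $\mathcal C$. The \emph{skeleton} of $\mathcal C$ is the set where $\min_ik_i\cdot\omega$ is attained twice. It lies on the lines $(k_i-k_{i'})^\perp$, which have order at most $2Q$. It is the union of the inner boundaries of the convex regions on which one $k_i$ is minimal. These boundaries are arcs, and consecutive ones overlap. So the skeleton is connected.

Every chord of $\mathcal C$ meets the skeleton, since otherwise both its ends would lie on one edge. Hence $\mathcal N(\mathcal C)$ is connected. Moreover, if $Q\le Q'\le\frac32Q$ and $\mathcal C'\subset\mathcal C$ is a $Q'$-cell, then the skeleton of $\mathcal C'$ lies in both $\mathcal N(\mathcal C)$ and $\mathcal N(\mathcal C')$.

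It follows that any $\omega^*$ satisfying \eqref{eq:Dio} is the limit of a polygonal path that starts in $\mathcal N$ of its $K_0$-cell. At stage $Q$, this path uses lines of order in $(Q,3Q]$ inside the $Q$-cell of $\omega^*$. Its corners and its non-clear points satisfy the hypothesis of Lemma~\ref{lem:ring}, because every line meeting a $Q$-cell has order greater than $Q$. We bypass each of these points by its ring. The rings are disjoint and stay in the cell, as $R_0$ is large. The resulting path is admissible.

It remains to join two adjacent $K_0$-cells. Let their common edge lie on the line $k'$. The lines crossing this edge correspond to an open cone in $\Z^3/\Z k'$, bounded by two vectors of norm at most $K_0$. Complete a primitive boundary vector to a basis, and add multiples of it to the second basis vector. This gives a primitive vector in the cone with norm between $C_2K_0$ and $2C_2K_0$, where $C_2=10\rho_0$.

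Lift this vector to $k\in\Z^3$ with $1\le\mu<2$. For small $\eta_1$, the crossing of $k$ and $k'$ is a junction. On either side of it, the line $k$ enters a $(|k|/2)$-cell and belongs to its set $\mathcal N$. That set is joined as above to $\mathcal N$ of the surrounding $K_0$-cell. This fixes all the constants.

\subsection{Equivalence along the network}
The corners and junctions of our paths are rational directions of polynomially bounded height. So the paths are covered by junction charts and, at distance at least $K^{-C_1-2}$ from the junctions, by simple charts. The first hypothesis of Lemma~\ref{lem:chart} holds for all of them.

The second hypothesis is needed only inside the $Q$-cell of some $\omega^*$, with $Q\asymp K$. If $|l|^{\tau+1}\le c\epsilon^aQ$, it follows from \eqref{eq:Dio} and the diameter of the cell. Otherwise $K\le C(|l|/\epsilon^a)^{\tau+1}$, and it follows from the first hypothesis.

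We take the centres of the simple charts from a fixed grid of polynomial mesh. There are then at most $M$ charts of order about $K$, for all $\omega^*$ together. By Sections~\ref{sec:charts} and~\ref{sec:junction}, the probability that the random amplitude bounds fail in some chart is $O(K_0^{-10})$. For fixed $\epsilon$, almost surely they fail in only finitely many charts.

Assume that they hold, and that the conclusion of Theorem~\ref{thm:open} holds. Each chart provides arcs of central classes. By Lemma~\ref{lem:channel} and Theorem~\ref{thm:open}, the classes of one arc are equivalent to each other and to the midpoints of their chords.

Consider two overlapping charts on one line $k$. Their arcs project, along $k$, to the boundary of a planar convex body. By (F3) and confinement, the normals of this body follow the frequencies of the model tori, up to an exponentially small error. So the two projections overlap, and the two arcs meet a common chord. They are therefore equivalent.

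At a junction, Proposition~\ref{prop:layer} links both halves of the weak channel to the strong channel. Thus \emph{all central classes along the network are equivalent}.

\subsection{The orbit}
Fix one of these classes. By compactness and Zorn's lemma, there is a minimal closed invariant set $\W$ carrying it.

Fix $\omega$ as in \eqref{eq:Dio}. The path to $\omega$ gives central classes $c_i$ whose normals tend to $\omega$, and $\W$-solutions $u_i$ of these classes. Any limit of the $c_i$ has normal $\omega$. The invariant measure on $\T_\omega$ is then minimizing for it, so the corresponding limit of the $u_i$ has $\T_\omega$ as its graph.

Let $O$ be an open set meeting $\T_\omega$. The flow on $\T_\omega$ is minimal. So for large $i$, every backward ray calibrated by $u_i$ visits $O$ at arbitrarily negative times.

The closure of the union of the orbits containing these rays is a closed invariant subset of $\W$. It carries $c_i$, and hence the fixed class. By minimality it equals $\W$. Therefore, for each $n$, the points of $\W$ whose orbit visits $O$ before time $-n$ form an open and dense subset of $\W$.

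Baire's theorem, applied to a countable base, gives an orbit that accumulates on all the tori in backward time. The symmetry $p\mapsto-p$ gives one that does so in forward time.

The probability of failure is $O(\log^{-10}(1/\epsilon))$. Hence the expected proportions of bad couplings in the intervals $[2^{-i-1},2^{-i}]$ are summable. Almost surely these proportions tend to zero. This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:unstable}, use only the part of the path to $\omega$ that lies beyond the finitely many bad charts. The same argument gives an orbit that accumulates both on $\T_\omega$ and on the support of a resonant minimizing measure. That support is disjoint from $\T_\omega$. So $\T_\omega$ is unstable, and Fubini's theorem completes the proof. \qed

\section{Discussion}

The splitting is never computed. If it were degenerate, the homoclinic excursions could be combined in too many ways for their endpoints to remain distinct. The resulting coincidences have a precision that is a power of $\delta$, while the Fourier modes needed to destroy them cost only $\delta^{o(1)}$. This margin is what allows analytic perturbations. It also means that we obtain no bound on the time of the motion.

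Three limitations remain.
\begin{itemize}
\item Three degrees of freedom are used in Birkhoff's theorem, in Theorem~\ref{thm:open} and in the planar geometry of the network.
\item The flat kinetic energy is used to make the orthogonality of resonances compatible with the decay of the Fourier coefficients.
\item Theorem~\ref{thm:main} gives an orbit closure of almost full measure, not a dense orbit. It says nothing about the islands inside the resonant zones.
\end{itemize}

\appendix
\section{Two proofs}

\begin{proof}[Proof of Lemma~\ref{lem:coincide}]
Fix a family. By the Cauchy--Binet formula, the projection of the simplex to some $30$ coordinates has volume at least $\delta^{2\vartheta}$. This projection contains a ball of radius $\rho=\delta^{32\vartheta}$.

Condition on all Fourier coefficients except the corresponding $30$ real ones, denoted $t\in\R^{30}$. The infimum $F(t)$ of the action over the family is concave. Its Lipschitz constant is at most $C\delta^{-3/5}$. Each almost minimizing curve provides a supergradient with error $\delta'=\delta^{0.99}$. So at a bad point $t$ there is $\xi_t$ such that
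\[
F(t')\le F(t)+\delta'+\xi_t\cdot(t'-t)-\epsilon\rho|t'-t|\qquad\text{for all }t' .
\]
If $|\xi-\xi_t|\le\epsilon\rho/2$, all maximum points of $F(t')-\xi\cdot t'$ lie within $2\delta'/\epsilon\rho$ of $t$. So bad points more than $4\delta'/\epsilon\rho$ apart have disjoint balls of such $\xi$. All these balls lie in a ball of radius $C\delta^{-3/5}$. Hence the bad set has Lebesgue measure at most
\[
C\bigl(\delta'\delta^{-3/5}\rho^{-2}\bigr)^{30}\le C\delta^{11}.
\]
The density of $t$ is at most $\exp(C\log^{2/3}(1/\delta))=\delta^{-o(1)}$. The number of choices of coordinates is also $\delta^{-o(1)}$. For given $(k,j,O)$ there are $O(\delta^{-9})$ families, up to lattice translations. The Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chart}]
We use the usual averaging step, as in \cite{P93}. Let the perturbation have size $\epsilon'$. Solve the homological equation for the nonresonant harmonics up to a given order, and apply the time-one flow of the solution. This multiplies those harmonics by a factor $\epsilon'D$. Here $D$ is polynomial in the order and in the inverses of the divisors, of the radius in $I$, and of the loss of width. The harmonics that are not removed change by at most $\epsilon'D$ times the size of those removed.

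If $K>K_0^2$, we first perform stages $i=1,2,\dots$, with cut-offs $2^i\le\sqrt K$. Stage $i$ consists of $2^i$ steps and loses width $\eta/20i^2$. It takes place on a ball of radius
\[
\max\bigl((\epsilon^a2^{-i})^{C+2},K^{-C-2}\bigr),
\]
centred at the point where the current integrable part equals $\half$ and has its gradient along $\omega$.

After stage $i$, the perturbation is at most $C\epsilon\exp(-c\eta2^i/i^2)$, the size of the Fourier tail. For small $a$, the factor $\epsilon'D$ in the next stage is therefore at most $\epsilon^{2/3}$. The centre moves by much less than the next radius. At the end of these stages the perturbation is at most $\epsilon e^{-K^{1/3}}$.

In either case we now have $\epsilon'M\le e^{-K^{1/4}}$. The last stage consists of $\lceil K\rceil$ steps, with cut-off $L$, that retain the harmonics in $\Lambda$. It reduces the nonresonant harmonics of order at most $L$ to $O(e^{-K^{9/8}})$.

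The total loss of width is less than $\eta$, with room to repeat the last stage twice. The whole perturbation remains $O(\epsilon)$ on the final strip, which gives the bound on $P_l$. When the last stage is repeated after adding $\epsilon f_B$, the generating functions have size $M\|\epsilon f_B\|$, up to negligible terms. This gives \eqref{eq:response}.

Finally, cut off each generating function in $I$ outside its ball. Their $C^5$ norms have sum $o(\epsilon^{1/2})$. So $\Phi$ is globally defined and has the stated closeness to the identity.
\end{proof}

\end{document}
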